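\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BS}{{\mathbb S}_{10}}
\newcommand{\OP}{{\mathbb O}{\mathbb P}^2}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\hT}{\widehat{T}}
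\newcommand{\II}{{\rm II}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\pr}{{\rm pr}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\title{Quadratic entry loci and the Cayley plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify projective manifolds of secant defect $\delta \geq 5$ in which two general points lie on a quadric of dimension $\delta$. Up to isomorphic projection, they are the quadrics and certain linear sections of the spinor tenfold and of the Cayley plane. In particular, $\delta \leq 8$ unless the manifold is a quadric. This proves a conjecture of Ionescu and Russo in the range $\delta \geq 5$ and answers, for this class of manifolds, a question of Lazarsfeld and Van de Ven.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$, and $\BP V$ is the space of lines in a vector space $V$. By a {\em manifold} $X \subset \BP V$ we mean a nonsingular irreducible subvariety which spans $\BP V$ and is different from $\BP V$.

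Hwang's study \cite{Hw} of Legendrian cone structures was directed at the homogeneity of Fano contact manifolds, which he proposed to approach by determining their varieties of minimal rational tangents. Homogeneity has since been proved in \cite{OA} and \cite{HLW} (see also \cite{Fu26}), by means of the conics through two general points. The homogeneous Fano contact manifolds are the adjoint varieties. They belong, with $\delta = 1$, to the following larger class, for which the same classification problem can be posed.

\begin{definition}\label{d.lqel}
Let $X \subset \BP V$ be a manifold of dimension $n$.
\begin{itemize}
\item[(1)] The {\em secant variety} $SX$ is the closure of the union of the lines joining two points of $X$. The {\em secant defect} is $\delta = \delta(X) := 2n+1 - \dim SX$.
\item[(2)] The {\em entry locus} $\Sigma_v$ of $v \in SX \setminus X$ is the closure of the set of $x \in X$ such that the line through $x$ and $v$ meets $X$ in a second point.
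\item[(3)] Assume $\delta \geq 1$. We call $X$ an {\em LQEL manifold} if two general points of $X$ lie on a $\delta$-dimensional quadric contained in $X$. We call $X$ a {\em QEL manifold} if $\Sigma_v$ is a $\delta$-dimensional quadric for general $v \in SX$.
\end{itemize}
\end{definition}

The letters stand for (local) quadratic entry locus, and a QEL manifold is an LQEL manifold. Examples are the Grassmannians $\Gr(2,m)$, $m \geq 4$, with $\delta = 4$, the spinor tenfold $\BS \subset \BP^{15}$ with $\delta = 6$, and the Cayley plane $\OP \subset \BP^{26}$ with $\delta = 8$. Ionescu and Russo proposed the following in \cite{IR08}.

\begin{conjecture}\label{c.IR}
A linearly normal QEL manifold with Picard group $\Z \cdot \sO(1)$ is a linear section of a rational homogeneous variety.
\end{conjecture}

Behind it stands an older problem. Lazarsfeld and Van de Ven \cite{LV} asked whether a manifold with $SX \neq \BP V$ can have secant defect greater than $8$. Conjecture \ref{c.IR} predicts a negative answer for QEL manifolds.

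The main tool in the subject is the variety of minimal rational tangents $\sC_x \subset \BP T_{X,x}$, which here consists of the tangent directions of the lines on $X$ through $x$. Russo proved the following in Theorems 2.1 and 2.3 of \cite{Ru}.

\begin{theorem}\label{t.Russo}
Let $X \subset \BP V$ be an LQEL manifold of dimension $n$ and secant defect $\delta$, and let $x, y \in X$ be general points.
\begin{itemize}
\item[(a)] The $\delta$-dimensional quadric $Q_{x,y} \subset X$ through $x$ and $y$ is unique and nonsingular. Its conics have degree $n + \delta$ with respect to $-K_X$. As $y$ varies, its tangent spaces at $x$ sweep out a dense subset of $T_{X,x}$.
\item[(b)] If $\delta \geq 3$, then $\Pic X = \Z \cdot \sO(1)$, and $\sC_x \subset \BP T_{X,x}$ is a QEL manifold of dimension $\frac{n+\delta}{2} - 2$ and secant defect $\delta - 2$, with $S\sC_x = \BP T_{X,x}$.
\end{itemize}
\end{theorem}

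From this, Russo deduced that $2^{\lfloor (\delta-1)/2 \rfloor}$ divides $n - \delta$, and he treated the range $\delta \geq n/2$. Nash \cite{Na} explained the divisibility by K-theory. Fu \cite{Fu08} showed that $\delta \leq 2\lfloor \log_2 n \rfloor + 2$ unless $X$ is a quadric. Fu and Hwang \cite{FH} classified the QEL manifolds which are base loci of special birational transformations of type $(2,1)$, by the method of prolongations whose contact version is the subject of \cite{Hw}. As far as we know, no bound on $\delta$ independent of $n$ has been established. We prove the following.

\begin{theorem}\label{t.main}
An LQEL manifold of secant defect $\delta \geq 5$ is projectively equivalent to one of the following.
\begin{itemize}
\item[(1)] A nonsingular quadric hypersurface.
\item[(2)] The spinor tenfold $\BS \subset \BP^{15}$ $(\delta = 6)$, or a nonsingular hyperplane section of it $(\delta = 5)$.
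\item[(3)] A nonsingular linear section of codimension $8 - \delta \leq 3$ of the Cayley plane $\OP \subset \BP^{26}$, or an isomorphic projection of such a section.
\end{itemize}
In particular, an LQEL manifold other than a quadric has $\delta \leq 8$, with equality only for the Cayley plane and its isomorphic projections.
\end{theorem}

Thus Conjecture \ref{c.IR} holds for $\delta \geq 5$. We do not settle it for $\delta \leq 4$, nor do we answer the question of \cite{LV} for manifolds which are not LQEL. Here are two applications in which the hypothesis on entry loci is automatic.

\begin{corollary}\label{c.main}
\begin{itemize}
\item[(1)] Let $X \subset \BP V$ be a manifold whose ideal is generated by quadrics with only linear first syzygies. If $\delta(X) \geq 5$, then $X$ is a quadric or a linear section of $\BS$ or of $\OP$.
\item[(2)] Suppose that the base scheme of a quadratic Cremona transformation of $\BP^m$ is nonsingular and connected of dimension $n$, with $m \leq 2n-3$. Then it is the Cayley plane.
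\end{itemize}
\end{corollary}

Theorem \ref{t.main} follows from Theorem \ref{t.full} and Theorem \ref{t.Cayley}. The first determines $\sC_x$ and contains the bound on $\delta$. Its proof uses the familiar fact that an elementary contraction of fiber type contracts no divisor to a subset of codimension two. We apply this kind of argument to the tangent lines of one manifold and to the secant lines of its variety of minimal rational tangents. The result is an exact sequence in codimension one, whose first Chern class determines $n - \delta$. The second theorem recovers $X$ from $\sC_x$ through a cubic form, whose construction follows Zak's treatment of Severi varieties (\cite{Za}, \cite{LV}).

\section{Entry loci and second fundamental forms}\label{s.full}

In this section we classify the manifolds that can occur as $\sC_x$ in Theorem \ref{t.main}.

\begin{theorem}\label{t.full}
Let $Y \subset \BP V$ be a QEL manifold with $SY = \BP V$ and secant defect $\delta \geq 3$. Then $Y$ is a quadric, a transversal linear section of $\Gr(2,5) \subset \BP^9$ of codimension $4 - \delta$, or a transversal linear section of $\BS \subset \BP^{15}$ of codimension $6-\delta$.
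\end{theorem}

The proof occupies the whole section. We first fix notation.

\begin{definition}\label{d.notation}
Let $X \subset \BP V$ be a manifold of dimension $n$ and secant defect $\delta$.
\begin{itemize}
\item[(1)] Put $e = e(X) := n - \delta$, and let $h$ be the hyperplane class. Denote by $\hT_x \subset V$ the affine tangent space at $x$, and by $\hT_X \subset V \otimes \sO_X$ the vector bundle formed by these spaces.
\item[(2)] When a point $x \in X$ is fixed, we choose a vector representing it, denoted again by $x$, and write
$$T := \hT_x/\C x \cong T_{X,x}, \qquad N := V/\hT_x.$$
Let $\pi : V \to N$ be the quotient map and let $\II : \Sym^2 T \to N$ be the second fundamental form.
\end{itemize}
\end{definition}

Note that $\dim N \geq e+1$, with equality exactly when $SX = \BP V$. An LQEL manifold has $e = 0$ exactly when it is a quadric. If $X$ is an LQEL manifold with $\Pic X = \Z h$, then $-K_X = \frac{n+\delta}{2} h$ by Theorem \ref{t.Russo} (a), so that
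\begin{equation}\label{e.c1}
c_1(\hT_X) = -\Big(\frac{e}{2} + 1\Big) h.
\end{equation}
The passage from $X$ to $\sC_x$ in Theorem \ref{t.Russo} (b) halves the invariant $e$. Since $\sC_x$ consists of directions of lines, $\II(a,a) = 0$ for every $a \in T$ representing a point of $\sC_x$.

\begin{lemma}\label{l.quadric}
Let $X$ be an LQEL manifold, let $x,y \in X$ be general points and put $Q = Q_{x,y}$.
\begin{itemize}
\item[(i)] The space $\hT_x \cap \hT_y$ maps isomorphically onto $T_{Q,x} \subset T$.
\item[(ii)] There is a nondegenerate quadratic form $\kappa$ on $T_{Q,x}$, whose zeros are the directions of the lines on $Q$ through $x$, such that $\II(w,w) = \kappa(w)\, \pi(y)$ for all $w \in T_{Q,x}$.
\end{itemize}
In particular, $\II : \Sym^2 T \to N$ is surjective.
\end{lemma}

\begin{proof}
Let $U \subset V$ be the span of $Q$. As $y \notin \hT_x$, the affine tangent spaces of $Q$ at $x$ and at $y$ are distinct hyperplanes of $U$, and their intersection does not contain $x$. This intersection has dimension $\delta$. So has $\hT_x \cap \hT_y$, by Terracini's lemma. This gives (i). Statement (ii) holds because $\II$ restricts to the second fundamental form of the nonsingular quadric $Q$, and $\pi(U) = \C \pi(y)$. The vectors $\pi(y)$ span $N$, so $\II$ is surjective.
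\end{proof}

\begin{definition}\label{d.secant}
Let $X \subset \BP V$ be a manifold of dimension at least $2$.
\begin{itemize}
\item[(1)] Let $M$ be the blow-up of $X \times X$ along the diagonal, let $E$ be the exceptional divisor, and let $h_1, h_2$ be the pullbacks of $h$ by the two projections. The secant and tangent lines form a subbundle $\sE \subset V \otimes \sO_M$ of rank two. It contains $\sO(-h_1)$ and $\sO(-h_2)$ as subbundles, and $\det \sE = \sO(E - h_1 - h_2)$.
\item[(2)] Put $\bS := \BP \sE$ and $\bT := \BP \hT_X$, with the natural morphisms
$$f : \bS \to \BP V \quad \mbox{ and } \quad g : \bT \to \BP V.$$
We write $H$ for the pullback of the hyperplane class by $f$ or $g$, and we keep the symbols $E, h_1, h_2$ for pullbacks to $\bS$. For $v \notin X$, the fiber $g^{-1}(v)$ is identified with $f^{-1}(v) \cap E$.
\end{itemize}
\end{definition}

\begin{lemma}\label{l.classes}
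On $f^{-1}(\BP V \setminus X)$ we have $h_1 \sim h_2 \sim H + E$. In particular, $E$ is ample on $f^{-1}(v)$ for every $v \notin X$.
\end{lemma}

\begin{proof}
On this open set, $\sO(-H) \oplus \sO(-h_i) \to \sE$ is an isomorphism for $i = 1,2$. Taking determinants gives the first assertion. The map $f^{-1}(v) \to X \times X$ is injective, so $h_1 + h_2 \sim 2E$ is ample on $f^{-1}(v)$.
\end{proof}

\begin{lemma}\label{l.connected}
Let $Y \subset \BP V$ be a QEL manifold of dimension at least $2$ with $SY = \BP V$. Then $Y$ is linearly normal. If $\delta(Y) \geq 2$, then $g : \bT \to \BP V$ is surjective, and its general fiber is connected of dimension $\delta(Y) - 1$.
\end{lemma}

\begin{proof}
Let $v \in \BP V$ be general. The fiber $f^{-1}(v)$ has pure dimension $\delta(Y)$, and none of its components lies in $E$. Its part outside $E$ consists of the pairs of distinct points of the nonsingular quadric $\Sigma_v$ which are collinear with $v$. This is an open subset of the graph of an involution of $\Sigma_v$. Hence $f^{-1}(v)$ is irreducible. By Lemma \ref{l.classes}, the fiber $g^{-1}(v)$ is an ample divisor on it, so it is connected when $\delta(Y) \geq 2$.

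Suppose that $Y$ is the isomorphic projection from a point of a manifold $Y' \subset \BP V'$. Then $SY' \subset \BP V'$ is a hypersurface of degree at least $2$ which avoids the center of projection, and $f$ factors through the finite map $SY' \to \BP V$. This contradicts the irreducibility of $f^{-1}(v)$.
\end{proof}

The next two propositions are the heart of the argument.

\begin{proposition}\label{p.tangent}
Let $Y$ be as in Theorem \ref{t.full} and assume that it is not a quadric. Fix a general point $y \in Y$, and let $\Gamma \subset \BP T$ be the set of $[w]$ such that $\II(w,w) = 0$ or $\II(w, \cdot) : T \to N$ is not surjective. Then $\Gamma$ has codimension at least $2$.
\end{proposition}

\begin{proof}
We claim that the critical locus of $g : \bT \to \BP V$ contains no divisor. Suppose that it contains a prime divisor $D$. Since $\Pic Y = \Z h$, we can write $D \sim a h + bH$. By generic smoothness, $D$ is disjoint from a general fiber of $g$. This fiber has positive dimension and $h$ is ample on it, so $a = 0$. By Lemma \ref{l.connected}, we have $g_* \sO_{\bT} = \sO_{\BP V}$. Therefore $D = g^* B$ as divisors, for a hypersurface $B \subset \BP V$, and $B = g(D)$ is reduced and irreducible.

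At a general point of $D$, the map $D \to B$ is a submersion, and a local equation of $B$ pulls back to a local equation of $D$. So $g$ is a submersion at this point. This contradiction proves the claim.

Let $v \in \hT_y$ have image $w \in T$. The cokernel of ${\rm d} g$ at $(y, [v])$ is isomorphic to $N/\II(w, T)$. So the claim shows that, for general $y$, the map $\II(w, \cdot)$ is surjective for $[w]$ outside a subset of codimension at least $2$.

Finally, $\dim N = e(Y) + 1 \geq 2$ and $\II$ is surjective. Thus the components of $\II$ include two independent quadrics. They are irreducible because they contain the manifold $\sC_y$. Hence their common zeros have codimension $2$.
\end{proof}

\begin{proposition}\label{p.secant}
Let $Z \subset \BP T$ be a manifold of dimension at least $2$ and codimension at least $2$, with $\Pic Z = \Z h$, $SZ = \BP T$ and $\delta(Z) \geq 1$. Let $\Gamma \subset \BP T$ be a closed subset of codimension at least $2$. Then the pairs of distinct points of $Z$ which span a line contained in $\Gamma$ form a subset of codimension at least $2$ in $Z \times Z$.
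\end{proposition}

\begin{proof}
We use Definition \ref{d.secant} for $Z$. Suppose that a general point of some prime divisor of $Z \times Z$ spans a line in $\Gamma$. Let $D \subset \bS$ be the preimage of the strict transform of this divisor. Then $f(D) \subset \Gamma$ and
$$D \sim a_1 h_1 + a_2 h_2 - \mu E \quad \mbox{ with } a := a_1 + a_2 > 0.$$
Choose a line $L \subset \BP T$ disjoint from $\Gamma \cup Z$. Then $D$ is disjoint from $f^{-1}(L)$, and Lemma \ref{l.classes} gives
$$aH + (a - \mu) E \sim 0 \quad \mbox{ on } f^{-1}(L).$$
All fibers of $f$ have positive dimension. Intersecting with a curve in a fiber over $L$, we get $\mu = a$. Intersecting with a curve which maps onto $L$, we then get $a = 0$, a contradiction.
\end{proof}

When the Picard group is larger, we use the classification in Theorem 2.2 of \cite{IR10}. It says that a linearly normal manifold of dimension $p$, in which two general points lie on an irreducible conic, either has Picard group $\Z h$ or is one of the following:
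\begin{itemize}
\item[(i)] the Veronese variety $v_2(\BP^p)$;
\item[(ii)] the projection of $v_2(\BP^p)$ from the span of $v_2(\BP^s)$, where $0 \leq s \leq p-2$;
\item[(iii)] a hyperplane section of a Segre variety $\BP^a \times \BP^b$ with $a, b \geq 2$;
\item[(iv)] a Segre variety $\BP^a \times \BP^b$.
\end{itemize}

\begin{lemma}\label{l.scroll}
Let $Z \subset \BP T$ be a QEL manifold of dimension $p \geq 2$ with $SZ = \BP T$. If $\Pic Z \neq \Z h$, then $Z$ is a rational normal scroll.
\end{lemma}

\begin{proof}
By Lemma \ref{l.connected}, $Z$ is in the above list. Also $\dim T = 2p + 2 - \delta(Z) \leq 2p+1$. This inequality excludes (i) and (iii). In (ii), it forces $s = p-2$, which gives a scroll. In (iv), it leaves the scrolls $\BP^1 \times \BP^{p-1}$ and $\BP^2 \times \BP^2 \subset \BP^8$. The last is excluded because its secant variety is a hypersurface.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.full}]
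Put $e = e(Y)$ and assume $e > 0$. Fix a general point $y \in Y$, and let $\Gamma \subset \BP T$ be as in Proposition \ref{p.tangent}. By Theorem \ref{t.Russo}, the variety $Z := \sC_y \subset \Gamma$ is a QEL manifold with $SZ = \BP T$ and $e(Z) = e/2$. Its dimension is at least $2$. If $k$ denotes its codimension, then
$$k = \frac{e}{2} + 1 \geq 2 \quad \mbox{ and } \quad \dim N = e + 1 = 2k-1.$$
We will show that $e$ is $4$ or $2$.

First assume that $\Pic Z = \Z h$. The bundle $\sN := (T \otimes \sO_Z)/\hT_Z$ has rank $k$. By (\ref{e.c1}) for $Z$,
\begin{equation}\label{e.first}
c_1(\sN) = \Big(\frac{e}{4} + 1\Big) h.
\end{equation}
For $[a] \in Z$, put $N_a := \II(a, T) \subset N$. Since $\II$ vanishes on $Z$, the map $\II(a, \cdot)$ kills the affine tangent space of $Z$ at $[a]$. In particular $\dim N_a \leq k$. Fix a general point $[b] \in Z$. The maps $\II(a,\cdot)$ define a homomorphism
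$$\psi : \sN \longrightarrow (N/N_b) \otimes \sO_Z(1).$$
The vector $b$ defines a section $\bar b$ of $\sN$, and $\psi(\bar b) = 0$ because $\II(a,b) \in N_b$.

By Proposition \ref{p.secant}, there is an open subset $Z^\circ \subset Z \setminus \{[b]\}$, with complement of codimension at least $2$, such that the line through $[a]$ and $[b]$ is not contained in $\Gamma$ for $[a] \in Z^\circ$. Given such an $[a]$, choose a point $[a + tb] \notin \Gamma$. Then $\II(a+tb, \cdot)$ is surjective, so $N_a + N_b = N$ and $\psi$ is surjective at $[a]$. Moreover
$$0 \neq \II(a+tb, a+tb) = 2t\, \II(a,b),$$
so $\bar b$ does not vanish at $[a]$. It follows that $\dim N/N_b \leq k-1$. The opposite inequality holds because $\dim N_b \leq k$. Thus we have an exact sequence of vector bundles
$$0 \longrightarrow \sO \longrightarrow \sN \longrightarrow \sO(1)^{\oplus (k-1)} \longrightarrow 0 \quad \mbox{ on } Z^\circ.$$
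Consequently $c_1(\sN) = \frac{e}{2}h$. Comparison with (\ref{e.first}) gives $e = 4$.

Next assume that $\Pic Z \neq \Z h$. By Lemma \ref{l.scroll}, $Z$ is a rational normal scroll of codimension $k$. So there are linear maps $r_1, r_2 : T \to \C^{k+1}$ such that the components of $r_1(w) \wedge r_2(w)$ generate the ideal of $Z$. Hence
$$\II(w,w) = \rho\big(r_1(w) \wedge r_2(w)\big)$$
for some linear map $\rho : \wedge^2 \C^{k+1} \to N$. Let $L \subset \BP T$ be a line disjoint from $\Gamma$. On $L$, the maps $r_1$ and $r_2$ span a subbundle $\sP \cong \sO(-1)^{\oplus 2}$ of $\C^{k+1} \otimes \sO_L$. The bundle $\sG := \sP \wedge \C^{k+1}$ has rank $2k-1$ and degree $-2(k-2)$. Since $\II(w,T) \subset \rho(\sG_{[w]})$, the homomorphism $\rho : \sG \to N \otimes \sO_L$ is surjective, hence an isomorphism. Thus $k = 2$ and $e = 2$.

Now $Y$ is linearly normal of codimension $e+1$ by Lemma \ref{l.connected}. It has $\Pic Y = \Z h$ and $-K_Y = (\dim Y - \frac{e}{2})h$. If $e = 2$, then $Y$ is a del Pezzo manifold of codimension $3$, hence of degree $5$. By \cite{Fj}, it is a transversal linear section of $\Gr(2,5)$. If $e = 4$, then $Y$ is a prime Fano manifold of index $\dim Y - 2$ and codimension $5$, hence of genus $7$. By \cite{Mu89} and \cite{Mu95}, it is a transversal linear section of $\BS$. The codimension of the section is determined by $\dim Y = e + \delta$.
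\end{proof}

\begin{remark}
The bound $\delta \leq 8$ does not depend on the theorems of Fujita and Mukai. Suppose that an LQEL manifold had $e > 0$ and $\delta \geq 9$. Applying Theorem \ref{t.Russo} (b) three times, we would get three manifolds as in Theorem \ref{t.full}, with invariants $e/2$, $e/4$ and $e/8$. These cannot all belong to $\{2,4\}$.
\end{remark}

\section{Spinors and the Cayley plane}\label{s.Cayley}

The case in which $\sC_x$ is a linear section of $\BS$ is settled by the following result.

\begin{theorem}\label{t.Cayley}
Let $X \subset \BP V$ be a linearly normal LQEL manifold with $\delta \geq 5$ and $e(X) = 8$. Then $\delta \leq 8$, and $X$ is a transversal linear section of $\OP \subset \BP^{26}$ of codimension $8 - \delta$.
\end{theorem}

We recall the spinor description of the varieties involved.

\begin{definition}\label{d.spinor}
Let $R$ be a $10$-dimensional vector space with a nondegenerate quadratic form $q$, whose polarization is denoted by the same letter. Let $Q^8 \subset \BP R$ be the quadric $q = 0$, and let $W$ and $W^*$ be the half-spin representations, of dimension $16$. Clifford multiplication by $u \in R$ gives symmetric maps $W \to W^*$ and $W^* \to W$ with $u \cdot (u \cdot s) = q(u) s$. Define $\beta : \Sym^2 W \to R$ by
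$$q(\beta(s,s'), u) = \langle u \cdot s, s' \rangle,$$
and write $\beta(s) = \beta(s,s)$.
\end{definition}

The following facts are standard; see \cite{Mu95}, \cite{Ot}, \cite{Za} and \cite{IM}.
\begin{itemize}
\item[(S1)] We have $\beta(s) \cdot s = 0$ and $q(\beta(s)) = 0$ for all $s \in W$. The ten components of $\beta$ generate the ideal of $\BS \subset \BP W$. As $\BS$ is arithmetically Cohen--Macaulay, their restrictions generate the ideal of any transversal linear section of positive dimension.
\item[(S2)] For $[u] \in Q^8$, the space $W_u := \{ s \in W : u \cdot s = 0\}$ has dimension $8$. It equals $u \cdot W^*$ and satisfies $\beta(W_u) \subset \C u$. These spaces form a spinor bundle $\sS \subset W \otimes \sO_{Q^8}$, and $H^1(Q^8, \sS(i)) = 0$ for all $i$.
\item[(S3)] The Cayley plane $\OP \subset \BP(\C \oplus W \oplus R)$ is the closure of the set of points $[1 : s : \beta(s)]$. The cubic
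$$F_0(t,s,u) := t\, q(u) - 2 q(\beta(s), u)$$
is singular along it. For $c \leq 3$, the group $H^{2c}(\OP, \Z)$ is generated by $h^c$.
\end{itemize}

Let $X$ be as in Theorem \ref{t.Cayley} and let $x \in X$ be a general point. Theorems \ref{t.Russo} and \ref{t.full} show that $c := 8 - \delta$ satisfies $0 \leq c \leq 3$, and that we may identify $T$ with a subspace of codimension $c$ in $W$ so that $\sC_x = \BS \cap \BP T$. By (S1) and Lemma \ref{l.quadric}, there is a surjective linear map $\pr : R \to N$ with
\begin{equation}\label{e.pr}
\II(s,s) = \pr(\beta(s)) \quad \mbox{ for all } s \in T.
\end{equation}
Thus $\dim N$ is $9$ or $10$. Every hyperplane section of $X$ is a prime divisor, because $\Pic X = \Z h$. Hence
\begin{equation}\label{e.base}
X \cap \BP \hT_x \ \mbox{ has codimension at least $2$ in } X.
\end{equation}
To exclude $\dim N = 9$, we need a criterion for the QEL property.

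\begin{lemma}\label{l.Terracini}
Let $X \subset \BP V$ be an LQEL manifold of dimension and codimension at least $2$ with $SX = \BP V$. If $X$ is not a QEL manifold, then the set of $(x,y) \in X \times X$ with $\hT_x + \hT_y \neq V$ contains a divisor.
\end{lemma}

\begin{proof}
Suppose that it contains no divisor. Let $S_1, S_2 \subset \bS$ be the sections defined by $\sO(-h_1)$ and $\sO(-h_2)$. Outside $S_1 \cup S_2 \cup E$, the cokernel of ${\rm d} f$ at a point over $(x,y)$ is isomorphic to $V/(\hT_x + \hT_y)$. We have $f(S_i) = X$, and $f(E) = \BP V$ by Lemma \ref{l.classes}. So $f$ is a submersion at a general point of every prime divisor whose image is a hypersurface.

It follows that the finite part of the Stein factorization of $f$ is unramified in codimension one. It is therefore an isomorphism, by purity of the branch locus and the simple connectedness of $\BP V$. Hence a general fiber of $f$ is irreducible of dimension $\delta$, and a general entry locus is irreducible of dimension at most $\delta$. Since it contains some $Q_{x,y}$, it equals this quadric. So $X$ is a QEL manifold.
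\end{proof}

\begin{proposition}\label{p.ten}
In the setting of Theorem \ref{t.Cayley}, the map $\pr$ in {\rm (\ref{e.pr})} is an isomorphism.
\end{proposition}

\begin{proof}
Suppose that $\dim N = 9$, that is, $SX = \BP V$. Since $e(X) = 8$, Theorem \ref{t.full} shows that $X$ is not a QEL manifold. The set in Lemma \ref{l.Terracini} is symmetric and contains a divisor, so it contains a divisor of $\{x\} \times X$. Thus the generically surjective homomorphism $\pi : \hT_X \to N \otimes \sO_X$ drops rank along a divisor. Its kernel $\sK$ has rank $\delta$, and (\ref{e.c1}) gives
$$c_1(\sK) = (\tau - 5)h \quad \mbox{ for some } \tau \geq 1.$$

The inclusion $\sK \subset \hT_x \otimes \sO_X$ induces $\sK \to T \otimes \sO_X$. Composing with $\beta$, we obtain
$$\Sym^2 \sK \longrightarrow R \otimes \sO_X.$$
Let $y \in X$ be general and put $Q = Q_{x,y}$. By Lemma \ref{l.quadric}, the fiber $\sK_y$ maps isomorphically onto $T_{Q,x}$, and the quadric $\kappa = 0$ lies in $\sC_x$. So the restriction of $\beta$ to $T_{Q,x}$ equals $\kappa \cdot u(y)$ for a vector $u(y) \in R$, with $q(u(y)) = 0$ and $\pr(u(y)) = \pi(y)$.

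Hence the image of $\Sym^2 \sK$ lies in a saturated subsheaf $\sO(-j) \subset R \otimes \sO_X$ of rank one, which defines the rational map $y \mapsto [u(y)]$. This map is not constant, so $j \geq 1$. The resulting quadratic form on $\sK$, with values in $\sO(-j)$, is generically nondegenerate. Its discriminant is a nonzero section of $\sO(10 - 2\tau - \delta j)$. Since $\tau \geq 1$ and $\delta \geq 5$, we conclude that $j = 1$.

By linear normality, the map $y \mapsto [u(y)]$ is then induced by a linear map $\sigma : V \to R$. Its image lies in $Q^8$ and dominates $\BP N \cong \BP^8$, so it is dense in $Q^8$. Thus $\sigma$ is surjective. The linear maps $\pr \circ \sigma$ and $\pi$ define the same rational map on $X$. Their ratio is a rational function which is regular outside $X \cap \BP \hT_x$, hence constant by (\ref{e.base}). So we may assume that $\pr \circ \sigma = \pi$.

For $y' \in Q$ near $y$, the fiber $\sK_{y'}$ also maps onto $T_{Q,x}$, so $[u(y')] = [u(y)]$. Therefore $\sigma$ sends the span $U$ of $Q$ into the line $\C u(y)$, on which $\pr$ is injective. It follows that $\sigma$ vanishes on $U \cap \hT_x$. These subspaces span $\hT_x$ by Theorem \ref{t.Russo} (a). Thus the surjection $\sigma$ factors through $N$, contradicting $\dim N < \dim R$.
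\end{proof}

From now on we identify $N$ with $R$ by means of $\pr$. By Lemma \ref{l.quadric} and (S1), the projection $\pi$ sends $X$ into $Q^8$. Its image has dimension $e(X) = 8$ by Terracini's lemma. So it is dense in $Q^8$. By Lemma \ref{l.quadric} again, the same is true of the rational map $\BP T \dashrightarrow Q^8$ defined by $\beta$.

\begin{proposition}\label{p.cubic}
In the setting of Theorem \ref{t.Cayley}, there is a symmetric trilinear form $\Xi$ on $V$ such that $\Xi(x, \cdot, \cdot)$ is a nonzero multiple of $q \circ \pi$ for every general $x \in X$. The associated cubic hypersurface is singular along $X$.
\end{proposition}

\begin{proof}
Write $q_x := q \circ \pi$. This is a quadratic form on $V$ with kernel $\hT_x$. For general $y \in X$, the space $\pi(\hT_y)$ is the affine tangent space of $Q^8$ at $\pi(y)$. So $\hT_x + \hT_y$ is the hyperplane $q_x(y, \cdot) = 0$.

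The symmetric rational map $X \times X \dashrightarrow \BP V^*$ sending $(x,y)$ to $\hT_x + \hT_y$ is given by a section $\Xi$ of $\sO(i,i) \otimes V^*$, for some $i$, with no zeros in codimension one. It satisfies $\Xi(y,x) = \pm \Xi(x,y)$. On $\{x\} \times X$, the same map is given by $y \mapsto q_x(y, \cdot)$, which has no zeros in codimension one by (\ref{e.base}). Hence $i = 1$, and $\Xi(x, \cdot)$ is a nonzero multiple of $q_x$.

By linear normality, $\Xi$ is a trilinear form on $V$. It is symmetric in the last two variables, and symmetric or skew-symmetric in the first two. As it is nonzero, it is symmetric. Finally $\Xi(x,x,\cdot) = 0$, because $x$ lies in the kernel of $q_x$.
\end{proof}

To compare this cubic with $F_0$, we need to know the linear syzygies among the products of two components of $\beta|_T$.

\begin{lemma}\label{l.syzygy}
Let $T \subset W$ be a subspace of codimension $c \leq 3$ such that $\beta : \BP T \dashrightarrow Q^8$ is dominant. Let $C(s,u)$ be a polynomial on $T \oplus R$, linear in $s$ and quadratic in $u$, such that $C(s, \beta(s)) = 0$ for all $s \in T$. Then there are linear maps $\lambda : T \to \C$ and $\ell : R \to W$ such that
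$$C(s,u) = \lambda(s) q(u) - 4 q\big(\beta(s, \ell(u)), u\big).$$
\end{lemma}

\begin{proof}
Regard $C$ as a section $\gamma$ of $T^* \otimes \sO_{Q^8}(2)$. Let $[u] \in Q^8$ be general. By (S1), (S2) and dominance, the restriction of $\beta$ to $T \cap W_u$ is $u$ times a nonzero quadratic form. The hypothesis then shows that $\gamma$ at $[u]$ vanishes on $T \cap W_u$.

We have $T + W_u \neq W$ exactly when some nonzero $\alpha \in T^\perp \subset W^*$ annihilates $W_u = u \cdot W^*$, that is, when $u \cdot \alpha = 0$. For a fixed $\alpha \neq 0$, the solutions $u$ form an isotropic subspace of $R$, of dimension at most $5$. So the points $[u]$ with $T + W_u \neq W$ form a subset of dimension at most $4 + (c-1) \leq 6$ in $Q^8$. Outside this subset, $W/W_u = T/(T \cap W_u)$. Thus $\gamma$ defines there a section of $\sS^\perp(2)$, where $\sS^\perp \subset W^* \otimes \sO$ is the annihilator of $\sS$. This section extends to $Q^8$ by Hartogs' theorem.

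Clifford multiplication gives an exact sequence
$$0 \longrightarrow \sS(1) \longrightarrow W \otimes \sO(1) \longrightarrow \sS^\perp(2) \longrightarrow 0.$$
Since $H^1(Q^8, \sS(1)) = 0$, our section lifts to a linear map $R \to W$, which we write as $-4\ell$. Then $C(s,u) + 4q(\beta(s,\ell(u)),u)$ vanishes whenever $q(u) = 0$, so it is of the form $\lambda(s) q(u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.Cayley}]
Choose a splitting $V = \C x \oplus T \oplus R$ with $\hT_x = \C x \oplus T$, and write $(t,s,u)$ for the coordinates. In the chart $t = 1$, the manifold $X$ is, near $x$, a graph $u = \varphi(s)$. After rescaling $u$, we have
$$\varphi(s) = \beta(s) + O(|s|^3).$$
By Proposition \ref{p.cubic}, there is a cubic form $F$, singular along $X$, of the shape
$$F = t\, q(u) + C_{30} + C_{21} + C_{12} + C_{03},$$
where $C_{ij}$ has degree $i$ in $s$ and degree $j$ in $u$. The term of degree $3$ in the identity $F(1,s,\varphi(s)) = 0$ gives $C_{30} = 0$. The term of degree $2$ in $\partial_u F(1,s,\varphi(s)) = 0$ gives $C_{21} = -2q(\beta(s),u)$. Using $q(\beta(s)) = 0$, we obtain
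$$F(1,s,u) = q(u - \beta(s)) + C_{12}(s,u) + C_{03}(u).$$
The term of degree $5$ in $F(1,s,\varphi(s)) = 0$ now reads $C_{12}(s,\beta(s)) = 0$.

Let $\lambda$ and $\ell$ be given by Lemma \ref{l.syzygy} for $C_{12}$. For $\mu \in R^*$, define a linear embedding $\iota_\mu : V \to \C \oplus W \oplus R$ by
$$\iota_\mu(t,s,u) := \big(t + \lambda(s) + \mu(u),\ s + \ell(u),\ u\big).$$
Put $F_1 := F_0 \circ \iota_0$. Expanding $F_1$, we find that
$$F = F_1 + G(u) \quad \mbox{ and } \quad F_0 \circ \iota_\mu = F_1 + \mu(u)q(u)$$
for some cubic form $G$ on $R$.

The affine tangent space of $\OP$ at $[1:0:0]$ is $\{u = 0\}$. Hence, for every $\mu$, the linear space $\BP \iota_\mu(V)$ is transversal to $\OP$ at this point, and $\iota_\mu^{-1}(\OP)$ is, near $x$, a graph over $T$. Write $u = \varphi_1(s)$ for this graph when $\mu = 0$. By (S3), both $F_1$ and $\partial_u F_1$ vanish on it. On the other hand,
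$$\partial_u F_1(1,s,\varphi(s)) = -\partial_u G(\varphi(s)) = O(|s|^4).$$
The Hessian of $F_1$ with respect to $u$ is nondegenerate at $x$. Therefore $\varphi - \varphi_1 = O(|s|^4)$, and
$$G(\varphi(s)) = -F_1(1,s,\varphi(s)) = O(|s|^8).$$
The term of degree $6$ gives $G(\beta(s)) = 0$ for all $s \in T$. So $G$ vanishes on $Q^8$, and $G = \mu q$ for some $\mu \in R^*$. For this $\mu$, we have $F = F_0 \circ \iota_\mu$.

Near $x$, the equations $\partial_u F = 0$ define a submanifold of dimension $\dim T$. It contains both $X$ and $\iota_\mu^{-1}(\OP)$, so these have the same germ at $x$. Identifying $V$ with $\iota_\mu(V)$, we see that $X$ is an irreducible component of $\OP \cap \BP V$, of codimension $c \leq 3$ in $\OP$. By (S3), its class is a positive integral multiple of $h^c$, so $\deg X \geq \deg \OP$. But the degrees of the irreducible components of $\OP \cap \BP V$ add up to at most $\deg \OP$ (Example 12.3.1 of \cite{Ft}). So $X$ is the only component. The intersection is thus proper, hence Cohen--Macaulay. It is reduced at $x$, so it equals $X$ as a scheme.
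\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
The embedding of $X$ by the complete linear system $|\sO(1)|$ is an LQEL manifold with the same secant defect, and $X$ is an isomorphic projection of it. The manifolds in (1) and (2) admit no isomorphic projections, because their secant varieties fill the ambient space. So we may assume that $X$ is linearly normal.

Suppose that $X$ is not a quadric. Theorem \ref{t.full} applies to $\sC_x$ and shows that $e(X) = 2e(\sC_x)$ is $4$ or $8$. If $e(X) = 8$, we are in case (3) by Theorem \ref{t.Cayley}.

If $e(X) = 4$, then $\sC_x$ is a transversal linear section of $\Gr(2,5)$, and its ideal is generated by five quadrics. As $\II$ is surjective, we have $5 \geq \dim N \geq e(X) + 1 = 5$. So $X$ is a linearly normal prime Fano manifold of index $\dim X - 2$ and codimension $5$. By \cite{Mu89} and \cite{Mu95}, it is a transversal linear section of $\BS$. Since $\dim X = 4 + \delta \geq 9$, we are in case (2).
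\end{proof}

\begin{proof}[Proof of Corollary \ref{c.main}]
In (1), the general entry locus is a quadric by \cite{Ve} (see also Section 1 of \cite{Ru}). If $SX = \BP V$, apply Theorem \ref{t.full}. Otherwise apply Theorem \ref{t.main}, noting that the isomorphic projections in its case (3) have $SX = \BP V$.

In (2), let $d$ be the degree of the inverse transformation. By Section 2 of \cite{ES}, the base locus $X$ is a QEL manifold, $SX$ is a hypersurface, and $n + 2 = d(\delta+1)$. Thus $\delta = 2n+2-m \geq 5$. Theorem \ref{t.main} shows that $X$ is a linear section of $\OP$ of some codimension $c \leq 3$. Then $18 - c = d(9-c)$, which forces $c = 0$.
\end{proof}

\end{document}
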